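\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}

\title[Locating minimizers of quadratic and geometric programs]
{Cutting-plane methods for locating minimizers of quadratic and geometric programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

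\begin{document}

\begin{abstract}
We introduce a condition measure for convex functions, the height, which bounds the integer directions in which a function bends and ignores how strongly it bends.
We show that a point within distance $\eps$ of a minimizer can be found in time polynomial in the dimension and in the logarithms of the height, the search radius and $1/\eps$.
This settles two open problems.
First, Tardos's theorem extends from linear to separable convex quadratic programs: they can be solved exactly with a number of arithmetic operations polynomial in the encoding length of the constraint matrix alone.
This answers a question of V\'egh.
Second, the minimizer of an unconstrained geometric program, and hence the Kempf--Ness point of a torus orbit, can be approximated in polynomial time.
This was conjectured by B\"urgisser, Do\u{g}an, Makam, Walter and Wigderson.
\end{abstract}
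\maketitle

\section{Introduction}
This paper concerns convex programs of the form
\begin{equation}\label{eq:cp}
  \text{minimize } F(x) \quad\text{subject to}\quad x\in P=\{x\in\R^n : Ax\le b\},
\end{equation}
where $F\colon\R^n\to\R$ is convex and $A\in\Z^{m\times n}$.
Ellipsoid and interior-point methods find a point whose value is nearly optimal.
It can be much harder to find a point near an optimal solution, which following~\cite{EY} we call a \emph{strong approximation}.
For example, the function
\begin{equation}\label{eq:flat}
  4e^{x_1}+e^{-x_1}+e^{Nx_1+x_2}+e^{Nx_1-x_2}
\end{equation}
is described by $O(\log N)$ bits, but moving its minimizer by one unit in the second coordinate changes the value by only $O(2^{-N})$.

Our method has a parallel in the analysis of geometric programs by B\"urgisser, Li, Nieuwboer and Walter~\cite{BLNW}, which builds on work of Straszak and Vishnoi~\cite{SV}.
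They write a nearly optimal point as a combination of at most $n$ rays of a cone and cap the coefficients.
A gap property of the rays shows that capping does no harm.
The capped point is at most exponentially large, which suffices for an algorithm that depends logarithmically on the diameter.
We cap the \emph{gradient} instead of the point.
Once the ratios between its different orders of magnitude have been capped, the gradient of a very flat function behaves like that of a function with a sharp minimum.

\subsection{Computational problems}
Throughout, $\norm{\cdot}$ and $\dist$ refer to the $\ell_\infty$-norm, $a_1,\dots,a_m$ are the rows of $A$, and $X^*$ is the set of optimal solutions of~\eqref{eq:cp}.
A \emph{sign oracle} for~\eqref{eq:cp} fixes a subgradient $g(x)$ of $F$ at every point $x$.
Given $x\in\Q^n$ and $z\in\Z^n$, it returns $\sign\ip{g(x)}{z}\in\{-1,0,1\}$ and lists the inequalities that $x$ violates.
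The vector $b$ may be real.

\begin{problem}[Strong approximation]\label{prob:strong}
Given $A$, a sign oracle, an integer $R\ge1$ such that $X^*$ meets $[-R,R]^n$, and $\eps\in(0,1)$, find $x\in\Q^n$ with $\dist(x,X^*)\le\eps$.
\end{problem}

We will use it to solve two problems with explicit input.

\begin{problem}[Quadratic programming]\label{prob:qp}
Given $A\in\Z^{m\times n}$, a matrix $B\in\Z^{k\times n}$ with rows $\omega_1,\dots,\omega_k$, and rational vectors $b$, $c$ and $w\ge0$, solve~\eqref{eq:cp} exactly for
\begin{equation}\label{eq:qp}
  F(x)=\ip cx+\frac12\sum_{l=1}^k w_l\ip{\omega_l}{x}^2 ,
\end{equation}
or report that it is infeasible or unbounded.
\end{problem}

\noindent
Separable convex quadratic programming is the case $B=I$.

\begin{problem}[Minimizer of a geometric program]\label{prob:gp}
Given $\omega_1,\dots,\omega_k,\theta\in\Q^n$ and positive $q_1,\dots,q_k\in\Q$ such that
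\begin{equation}\label{eq:gp}
  \Phi(x)=\sum_{i=1}^k q_ie^{\ip{\omega_i}{x}}-\ip\theta x
\end{equation}
has a unique minimizer $x^*\in\R^n$, and $\eps\in(0,1)$, find $x\in\Q^n$ with $\norm{x-x^*}\le\eps$.
\end{problem}

\noindent
For $\theta=0$ this is an unconstrained geometric program, and the hypothesis says that $0$ lies in the interior of the convex hull of the exponents $\omega_i$.

\subsection{Motivations and prior work}

\subsubsection{Strongly polynomial quadratic programming}
Tardos~\cite{Tar} showed that linear programs can be solved with a number of arithmetic operations polynomial in the encoding length of $A$, whatever $b$ and $c$ are.
Convex quadratic programs can be solved in polynomial time~\cite{KTK}.
Granot and Skorin-Kapov~\cite{GS} removed the dependence on $b$ and $c$ in the strictly convex case, but their operation count still depends on the quadratic coefficients.
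V\'egh~\cite{Veg} removed this last dependence for minimum-cost flows with separable quadratic costs.
He asked for an extension to constraint matrices with bounded subdeterminants, as a counterpart of Tardos's theorem.
We know of no earlier answer.
The difficulty is that the weights $w_l$ may have arbitrarily different magnitudes, so that $F$ can be flat in the same way as~\eqref{eq:flat}.

\subsubsection{Torus actions and maximum likelihood}
Let a torus act on $\mathbb C^k$ with weights $\omega_i\in\Z^n$.
For a vector $v$ with nonzero entries, $\norm{e^{x/2}\cdot v}_2^2$ is the function~\eqref{eq:gp} with $q_i=|v_i|^2$ and $\theta=0$.
Its minimizer determines the \emph{Kempf--Ness point} $e^{x^*/2}\cdot v$, a shortest vector in the orbit of $v$.
In their study of robust orbit problems, B\"urgisser, Do\u{g}an, Makam, Walter and Wigderson~\cite{BDMWW} conjectured that $x^*$ can be approximated in time polynomial in the input length and $\log(1/\eps)$.
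As they point out, examples like~\eqref{eq:flat} prevent one from deducing this from the accuracy guarantees in~\cite{BLNW,SV}.
More recent first-order methods~\cite{DSW,Sak} likewise control values or gradients.

Problem~\ref{prob:gp} also describes maximum likelihood estimation in Poisson regression and log-linear models.
Binary and multinomial logistic regression reduce to it as well, with one extra variable per observation, by the identity
$\log\sum_i e^{y_i}=\min_t\bigl(\sum_i e^{y_i-t}+t-1\bigr)$.

\subsubsection{Separable programs and oracle models}
For general convex functions, no bounded number of oracle calls guarantees a strong approximation~\cite{NY}.
It is possible under strong convexity, or when $X^*$ is a rational polyhedron of small complexity~\cite{GLS,Jia}.
Linear programs with real right-hand sides are treated in~\cite{DVZ}.
For separable $F$, Hochbaum and Shanthikumar~\cite{HS} gave a strong approximation algorithm whose operation count is independent of $F$.
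However, it is polynomial in the largest subdeterminant $\Delta$ of $A$, which can be exponentially large even for $0/1$ matrices.
Chubanov~\cite{Chu} gave a polynomial-time method for arbitrary $A$ and polynomially computable separable objectives, with a running time that depends on the objective.

\subsection{Our results}

\subsubsection{General convex programs}
Let $\Omega_M=\{\omega\in\Z^n:\norm\omega\le M\}$.
We call $u,v\in\R^n$ \emph{$M$-conformal} if $\ip\omega u\ip\omega v\ge0$ for all $\omega\in\Omega_M$.

\begin{defn}[Height]\label{def:height}
A convex function $F\colon\R^n\to\R$ has \emph{height at most $M$} if, for all $x\in\R^n$ and all $M$-conformal $u,v$,
\begin{equation}\label{eq:exchange}
  F(x+u)+F(x+v)\le F(x)+F(x+u+v).
\end{equation}
\end{defn}

Convexity alone gives~\eqref{eq:exchange} when $u$ and $v$ point in the same direction.
Inequalities of this type are familiar from proximity theorems and test sets~\cite{HS,MSW}.
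Any sum of convex functions of linear forms $\ip\omega x$ with $\omega\in\Omega_M$ has height at most $M$.
A smooth function whose Hessians have condition number at most $\kappa$ has height at most $\lceil\sqrt{n\kappa}\,\rceil$ (Proposition~\ref{prop:examples}).

\begin{thm}\label{thm:main}
There is a deterministic algorithm that, given an instance of Problem~\ref{prob:strong} and an integer $M\ge1$ bounding the height of $F$ and the absolute values of the entries of $A$, solves it with
\[
  \poly\bigl(n,m,\log M,\log(R/\eps)\bigr)
\]
oracle calls and bit operations.
\end{thm}

The bound involves no Lipschitz, smoothness or growth constant, and the minimizer need not be unique or rational.
The dependence on $\log M$ cannot be removed (Example~\ref{ex:lower}).
For separable programs, the theorem replaces $\Delta$ by $\log\Delta$ in the result of~\cite{HS}.

\begin{cor}\label{cor:separable}
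Let $F(x)=\sum_i f_i(x_i)$ with $f_i\colon\R\to\R$ convex, let $b$ be rational, and let $\emptyset\ne P\subseteq[-R,R]^n$.
A point of $P$ within distance $\eps$ of $X^*$ can be found with a number of evaluations of the $f_i$, additions, subtractions, comparisons and bit operations that is polynomial in the encoding length of $(A,b)$ and $\log(R/\eps)$.
\end{cor}

\subsubsection{Quadratic programs}
Our first application answers V\'egh's question, with logarithmic dependence on the subdeterminants.

\begin{thm}\label{thm:qp}
Problem~\ref{prob:qp} can be solved with a number of arithmetic operations and comparisons polynomial in the encoding length of $A$ and $B$, independently of $b$, $c$ and $w$.
All intermediate numbers have encoding length polynomial in that of the input.
\end{thm}

The algorithm is therefore strongly polynomial whenever $A$ and $B$ have entries in $\{0,\pm1\}$.
For instance, it computes Wardrop equilibria in multicommodity networks with affine latencies in strongly polynomial time.
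Here $A$ expresses flow conservation and nonnegativity, and $\ip{\omega_l}x$ is the total flow on edge $l$.
As in Tardos's theorem, the dependence on the matrices remains, so we obtain no strongly polynomial algorithm for general linear programming.

\subsubsection{Geometric programs}
Our second application proves the conjecture of~\cite{BDMWW}, which is the case $\theta=0$.

\begin{thm}\label{thm:gp}
Problem~\ref{prob:gp} can be solved on a deterministic Turing machine in time polynomial in the encoding length of the input and $\log(1/\eps)$.
\end{thm}

In particular, every coordinate of a Kempf--Ness point can be computed with small \emph{relative} error, in floating-point form, even if it is doubly exponentially small.
Likewise, the coefficients of a logistic or Poisson regression can be approximated in polynomial time whenever the maximum likelihood estimate exists and is unique.
For $\theta=0$ we also give an interior-point algorithm with an explicit iteration bound (Theorem~\ref{thm:ipm}).

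\subsection{Organization of the paper}
In \S\ref{sec:height} we bound the height in examples and show that capped gradients control the distance to $X^*$.
In \S\ref{sec:algorithm} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:separable}.
Quadratic programs are treated in \S\ref{sec:qp} and geometric programs in \S\ref{sec:gp}.

\section{The condition measure and distance bounds}\label{sec:height}
From now on $M\ge1$ is an integer, the rows of $A$ lie in $\Omega_M$, and
\[
  K=(nM)^n .
\]

\subsection{Functions of bounded height}
The functions of height at most $M$ include all affine functions.
They are closed under nonnegative combinations, finite pointwise limits, and substitutions $x\mapsto x_0+\lambda x$ with $\lambda>0$.

\begin{prop}\label{prop:examples}
Let $\omega,\omega_1,\dots,\omega_k\in\Omega_M$.
\begin{enumerate}
\item[(a)] If $f\colon\R\to\R$ is convex, then $f(\ip\omega x)$ has height at most $M$.
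\item[(b)] For positive $q_i$, the function $\log\sum_i q_ie^{\ip{\omega_i}x}$ has height at most $2M$.
\item[(c)] Let $F$ be twice continuously differentiable, with positive definite Hessians of condition number at most $\kappa$. If $M\ge\sqrt{n\kappa}$, then $F$ has height at most $M$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) holds because $f(t+\alpha)+f(t+\beta)\le f(t)+f(t+\alpha+\beta)$ whenever $\alpha\beta\ge0$.
For smooth $F$, the right side of~\eqref{eq:exchange} minus the left side equals
\[
  \int_0^1\!\!\int_0^1\ip{u}{\nabla^2F(x+su+tv)\,v}\,ds\,dt .
\]
So it suffices to show $\ip u{Hv}\ge0$ for every Hessian $H$.
In (b) we have $H=\frac12\sum_{i,j}p_ip_j(\omega_i-\omega_j)(\omega_i-\omega_j)^T$ for a probability vector $p$, and the claim follows.

For (c), let $u,v$ be $M$-conformal Euclidean unit vectors and put $d=\norm{u-v}_2$.
If $d>0$, round $M(u-v)/d$ to a nearest integer vector $\omega\in\Omega_M$.
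Both $\ip\omega u$ and $-\ip\omega v$ are at least $(Md-\sqrt n)/2$.
Hence $d^2\le n/M^2\le1/\kappa$, and
\[
  4\ip u{Hv}\ge\lambda_{\min}(H)(4-d^2)-\lambda_{\max}(H)\,d^2\ge0 .\qedhere
\]
\end{proof}

The following adversary argument, in the style of~\cite{NY}, shows that the height must enter the complexity.

\begin{example}\label{ex:lower}
For $p\in\{1,\dots,M\}$, $\sigma=\pm1$ and $\eta>0$, the function
\[
  F(x)=|Mx_2-px_1|+\eta\,|x_1-\sigma|
\]
has height at most $M$ and minimizer $\sigma(1,p/M)$.
Use $+1$ as the subgradient of $|\cdot|$ at $0$.
If $Mz_2\ne pz_1$ and $\eta$ is small enough, the answer to a query $(x,z)$ is $\pm1$ and does not depend on $\sigma$.
For each query with $z\ne0$, an adversary discards the at most one value of $p$ with $Mz_2=pz_1$, and gives the majority answer among the remaining candidates.
Some $p$ survives the first $\lfloor\log_2M\rfloor$ queries, and for small $\eta$ both values of $\sigma$ are consistent with all answers.
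A deterministic algorithm thus needs more than $\log_2M$ queries, even for $n=2$, $R=1$ and $\eps=1/2$.
\end{example}

\subsection{Distance bounds from capped gradients}
We use the standard conformal decomposition of a vector.

\begin{lem}[Decomposition]\label{lem:decomp}
Every $u\in\R^n$ can be written as $u=\sum_{j=1}^r t_jz_j$ with $r\le n$, $t_j>0$, $z_j\in\Z^n\setminus\{0\}$ and $\norm{z_j}\le K$, such that for every $\omega\in\Omega_M$ each $\ip\omega{z_j}$ is zero or has the sign of $\ip\omega u$.
\end{lem}
\begin{proof}
The vectors $z$ satisfying these sign conditions form a polyhedral cone containing $u$.
It is pointed because $\Omega_M$ spans $\R^n$.
Each extreme ray is orthogonal to $n-1$ linearly independent elements of $\Omega_M$.
By Cramer's rule it contains a nonzero integer vector of norm at most $(n-1)!\,M^{n-1}\le K$.
Now apply Carath\'eodory's theorem.
\end{proof}

A \emph{partial sum} is a vector $u'=\sum_{j\in J}t_jz_j$ with $J\subseteq\{1,\dots,r\}$.
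Three consequences of the lemma will be used repeatedly.
\begin{enumerate}
\item[(P1)] For $\omega\in\Omega_M$, the number $\ip\omega{u'}$ lies between $0$ and $\ip\omega u$. In particular, $u'$ and $u-u'$ are $M$-conformal.
\item[(P2)] If $y$ and $y+u$ satisfy an inequality of $Ax\le b$, then so does $y+u'$.
\item[(P3)] If $\omega\in\Omega_M$ and $\ip\omega{z_j}\ne0$, then $|\ip\omega u|\ge t_j$.
\end{enumerate}
Property (P3) follows from integrality, which plays the role that the facet gap has in~\cite[Thm.~2.4]{BLNW}.

\begin{defn}
A \emph{capping} of $g\in\R^n$ is a vector $\bar g\in\Z^n$ such that $\sign\ip{\bar g}z=\sign\ip gz$ for all $z\in\Z^n$ with $\norm z\le K$.
\end{defn}

For a subgradient $g$ at $x$, the quantity $\ip g{x-x^*}$ can be tiny although $x$ is far from $X^*$.
The next result, on which all our cutting-plane algorithms rest, shows that this cannot happen after capping.

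\begin{prop}[Distance bound]\label{prop:sharp}
Let $F$ have height at most $M$, let $x\in\R^n$, and let $\bar g$ be a capping of a subgradient $g$ of $F$ at $x$.
Let $v$ be the sum of the rows $a_i$ with $\ip{a_i}x>b_i$, and put
\begin{equation}\label{eq:cut}
  \nu=(K\norm{\bar g}_1+1)\,v+\bar g .
\end{equation}
Then $\dist(x,X^*)\le K\ip\nu{x-x^*}$ for every $x^*\in X^*$.
\end{prop}
\begin{proof}
Decompose $x-x^*=\sum_jt_jz_j$ by Lemma~\ref{lem:decomp}.
A violated row has $\ip{a_i}{x-x^*}>0$, so $\ip{a_i}{z_j}\ge0$ for all $j$.
Let $J$ be the set of $j$ for which $z_j$ is orthogonal to all violated rows.
For $j\notin J$ we have $\ip v{z_j}\ge1$, and therefore $\ip\nu{z_j}\ge1$.

Let $u$ be a partial sum over a subset of $J$.
The point $x^*+u$ satisfies the inequalities violated by $x$, because $u$ is orthogonal to their rows.
It satisfies the others by (P2), so it is feasible.
The subgradient inequality, followed by~\eqref{eq:exchange} at $x^*$ for the pair $u$, $x-x^*-u$, gives
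\begin{equation}\label{eq:key}
  \ip gu\ \ge\ F(x)-F(x-u)\ \ge\ F(x^*+u)-F(x^*)\ \ge\ 0 .
\end{equation}
In particular $\ip g{z_j}\ge0$ for all $j\in J$.
Let $J_0=\{j\in J:\ip g{z_j}=0\}$.
For $j\in J$ we have $\ip\nu{z_j}=\ip{\bar g}{z_j}$.
This integer is $0$ if $j\in J_0$ and at least $1$ otherwise.

Let $u_0$ be the partial sum over $J_0$.
Then $\ip g{u_0}=0$, so $x^*+u_0\in X^*$ by~\eqref{eq:key}.
Consequently
\[
  \dist(x,X^*)\le\norm{x-x^*-u_0}\le K\sum_{j\notin J_0}t_j\le K\ip\nu{x-x^*}.\qedhere
\]
\end{proof}

\section{The cutting-plane method and complexity analysis}\label{sec:algorithm}

\subsection{Background}
Besides polynomial-time linear programming, we need two classical algorithms.

\emph{Simultaneous approximation}~\cite{LLL}.
Given $\alpha\in\Q^n$ and a rational $\delta\in(0,1)$, one can find in polynomial time $p\in\Z^n$ and an integer $1\le d\le2^{n^2}\delta^{-n}$ with $\norm{d\alpha-p}\le\delta$.

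\emph{The central-cut ellipsoid method}~\cite[\S3.2]{GLS}.
Fix a Euclidean ball of radius $R'\ge1$ about the origin and a target volume $V\in(0,1]$.
In each step the method proposes a rational center $x$, receives a nonzero integer vector $\nu$, and imposes the cut $\ip\nu y\le\ip\nu x$.
After $\poly(n,\log(R'/V))$ steps, the points $y$ of the ball that satisfy all cuts form a set of volume less than $V$.
The centers have encoding length $\poly(n,\log(R'/V))$, and each step takes polynomial time.

\subsection{Computing a capping}
The following is the rounding procedure of Frank and Tardos~\cite{FT}.
We include the proof to show that it needs only sign queries.

\begin{lem}\label{lem:cap}
Let $D=2^{n^2}(4nK)^n$ and $H=nKD+1$.
For any $g\in\R^n$, a capping $\bar g$ with $\norm{\bar g}_1\le H^n$ can be computed with $\poly(n,\log M)$ bit operations and queries $z\mapsto\sign\ip gz$.
\end{lem}
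\begin{proof}
Put $\delta=1/(4nK)$ and $g_1=g$.
Suppose $g_j\ne0$ and let $N_j=\norm{g_j}$.
Sign queries for $g_j$ identify a coordinate of absolute value $N_j$ and its sign.
Bisection against this coordinate gives $\alpha\in\Q^n$ with $\norm{\alpha-g_j/N_j}\le\delta/D$.
Simultaneous approximation then gives $p_j\in\Z^n$ and $1\le d_j\le D$ with
\begin{equation}\label{eq:dioph}
  \norm{d_jg_j/N_j-p_j}\le 2\delta=\frac1{2nK}.
\end{equation}
In particular $\norm{p_j}\le D$.
Set $g_{j+1}=d_jg_j-N_jp_j$.
By~\eqref{eq:dioph}, $g_{j+1}$ vanishes in every coordinate where $g_j$ equals $0$ or $\pm N_j$.
So the support shrinks, and $g_{r+1}=0$ for some $r\le n$.
Moreover, $g_{j+1}$ is the image of $g_j$ under a known integer matrix with entries of absolute value at most $2D$.
Every query above is therefore a query for $g$ of polynomial length.

Let $z\in\Z^n$ with $\norm z\le K$.
Then $d_j\ip{g_j}z=N_j\ip{p_j}z+\ip{g_{j+1}}z$, and $|\ip{g_{j+1}}z|\le N_j/2$ by~\eqref{eq:dioph}.
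Hence $\ip gz$ has the sign of the first nonzero integer among $\ip{p_1}z,\dots,\ip{p_r}z$, and vanishes if they all do.
These integers have absolute value at most $H-1$.
Thus $\bar g=\sum_jH^{r-j}p_j$ is a capping, and $\norm{\bar g}_1\le H^n$.
\end{proof}

\subsection{Locating a minimizer}
We have no way to test whether a given center of the ellipsoid method is close to $X^*$.
We therefore average the centers, using an accuracy certificate in the sense of Nemirovski, Onn and Rothblum~\cite{NOR}.
The error term in~\eqref{eq:field} below will be needed in \S\ref{sec:gp}.

\begin{prop}[Localization]\label{prop:locate}
Let $X^*$ be a closed convex set containing a point $x^*\in C=[-R,R]^n$, and let $L\ge1$.
Suppose that an oracle returns, for each $x\in\Q^n$, a vector $\nu(x)\in\Z^n$ with $\norm{\nu(x)}_1\le L$ and
\begin{equation}\label{eq:field}
  \dist(x,X^*)\le K\ip{\nu(x)}{x-x^*}+\eps/2 .
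\end{equation}
Then a point within distance $\eps$ of $X^*$ can be found with $\poly(n,\log(KLR/\eps))$ oracle calls and bit operations.
\end{prop}
\begin{proof}
Let $\tau$ be a power of two in $[\eps/(4K),\eps/(2K)]$, and let $C'=[-R-1,R+1]^n$.
Run the ellipsoid method from a ball containing $C'$, with target volume $(2\tau/L)^n$.
At a center outside $C'$, cut with the normal of a violated facet of $C'$.
At a center $x\in C'$, cut with $\nu(x)$.
If $\nu(x)=0$, return $x$ instead, which is correct by~\eqref{eq:field}.

Let $x_1,\dots,x_T$ be the centers in $C'$ and put $\nu_j=\nu(x_j)$.
No $y\in C$ satisfies $\ip{\nu_j}{x_j-y}\ge\tau$ for all $j$.
Otherwise the cube of radius $\tau/L$ about $y$ would survive all cuts, contrary to the volume bound.
So $T\ge1$, and by the minimax theorem there is a probability vector $\mu$ with
\[
  \max_{y\in C}\sum_j\mu_j\ip{\nu_j}{x_j-y}
  =\sum_j\mu_j\ip{\nu_j}{x_j}+R\,\Bigl\lVert\sum_j\mu_j\nu_j\Bigr\rVert_1\le\tau .
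\]
Find such a $\mu$ by linear programming and return $\bar x=\sum_j\mu_jx_j$.
Since $\dist(\cdot,X^*)$ is convex and $x^*\in C$, averaging~\eqref{eq:field} gives $\dist(\bar x,X^*)\le K\tau+\eps/2\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $x$, compute a capping of $g(x)$ by Lemma~\ref{lem:cap} and define $\nu(x)$ by~\eqref{eq:cut}.
Then
\[
  \norm{\nu(x)}_1\le L:=(KH^n+1)\,mnM+H^n,
\]
and $\log L$ is polynomial in $n$, $m$ and $\log M$.
Proposition~\ref{prop:sharp} gives~\eqref{eq:field}, so Proposition~\ref{prop:locate} applies.
\end{proof}

\subsection{Separable programs}
To pass from subgradients to function values we use the proximity argument of~\cite{HS}.

\begin{proof}[Proof of Corollary~\ref{cor:separable}]
Let $\eta$ be the largest power of two with $nK\eta\le\eps/3$.
Let $\tilde f_i$ interpolate $f_i$ linearly on the grid $\eta\Z$, and put $\tilde F(x)=\sum_i\tilde f_i(x_i)$.
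This function has height at most $1$.
Choose right derivatives as subgradients.
A sign query then asks for the sign of an integer combination of $2n$ values of the $f_i$, which can be formed by repeated doubling.
Theorem~\ref{thm:main} gives a point within $\eps/3$ of some minimizer $\tilde x$ of $\tilde F$ on $P$.
By linear programming we can move it into $P$ by at most $\eps/3$.
It remains to show $\dist(\tilde x,X^*)\le nK\eta$.

Choose $x^*\in X^*$ nearest to $\tilde x$ in the $\ell_1$-norm, and decompose $x^*-\tilde x=\sum_jt_jz_j$.
Suppose that $t_j>\eta$ for some $j$, and put $z=z_j$ and $s=t_j-\eta$.
If $z_i>0$, then $x^*_i-sz_i\ge\tilde x_i+\eta$.
So the slope of $f_i$ between $x^*_i-sz_i$ and $x^*_i$ is at least the right derivative of $\tilde f_i$ at $\tilde x_i$.
The symmetric statement holds if $z_i<0$.
Summing over $i$ gives
\[
  F(x^*)-F(x^*-sz)\ \ge\ s\,\tilde F'(\tilde x;z)\ \ge\ 0,
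\]
where the directional derivative is nonnegative because $\tilde x+t_jz\in P$ by (P2).
Also $x^*-sz\in P$ by (P2) and convexity.
This is an optimal solution nearer to $\tilde x$, a contradiction.
Hence all $t_j\le\eta$, as required.
\end{proof}

\section{Quadratic programs}\label{sec:qp}
Let $F$ be as in~\eqref{eq:qp} with $k\ge1$, and let $Q=\sum_lw_l\omega_l\omega_l^T$ be its Hessian.
Let $M$ bound the entries of $A$ and $B$ in absolute value.
By Proposition~\ref{prop:examples}(a), $F$ has height at most $M$ for all $c$ and $w$.

We call a procedure \emph{efficient} if it uses $\poly(n,m,k,\log M)$ arithmetic operations and comparisons, on numbers of encoding length polynomial in that of its input.
Gaussian elimination is efficient~\cite[\S1.4]{GLS}.
Tardos's theorem~\cite{Tar} says that linear programs are efficiently solvable if their constraint matrix is integral of encoding length $\poly(n,m,k,\log M)$, for any rational objective and right-hand side.

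As in~\cite{Veg}, we repeatedly find an inequality that can be dropped.
To do so, we determine the scale on which the slacks of an optimal solution are visible, and apply Theorem~\ref{thm:main} on that scale.

\subsection{Finding the scale}
Assume $X^*\ne\emptyset$.
For $x\in P$, let $s(x)=\sum_i(b_i-\ip{a_i}x)$ be the total slack.
Compute the following.
\begin{enumerate}
\item A minimizer $x_0$ of $s$ on $P$. Put $\sigma=s(x_0)$.
\item A minimizer $\hat x$ of $F$ on $x_0+\ker A$. Put $g=\nabla F(\hat x)$.
\item For each positive value $\lambda$ among $w_1,\dots,w_k$, the number
\begin{equation}\label{eq:gamma}
  \gamma(\lambda)=\max\bigl\{-\ip gz : Az\le0,\ \norm z\le1,\ \ip{\omega_l}z=0\text{ if }w_l>\lambda\bigr\}.
\end{equation}
Put $\rho=\max_\lambda\gamma(\lambda)/\lambda$, with $\rho=0$ if $w=0$.
\end{enumerate}
The point $\hat x$ exists because $x_0+\ker A\subseteq P$, so that $F$ is bounded below there.
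It is found by solving a linear system.
Steps (1) and (3) are covered by Tardos's theorem, so the whole computation is efficient.
Define
\[
  R=nK\max\{\sigma,K\rho\},\qquad \Gamma=2kn^3M^2K^3 .
\]

\begin{lem}[Scale]\label{lem:scale}
We have $\dist(\hat x,X^*)\le R$, and $R\le\Gamma s(x^*)$ for every $x^*\in X^*$.
\end{lem}
\begin{proof}
Let $x^*\in X^*$ and decompose $u=x^*-\hat x=\sum_jt_jz_j$ by Lemma~\ref{lem:decomp}.
By (P2), subtracting any partial sum from $x^*$ gives a feasible point.

For the first claim, consider $j$ with $t_j>\sigma$.
If $\ip{a_i}{z_j}>0$ for some $i$, then (P3) gives $\ip{a_i}u\ge t_j>\sigma\ge b_i-\ip{a_i}{\hat x}$, contradicting $x^*\in P$.
So $Az_j\le0$.
Both $x^*+t_jz_j$ and $x^*-t_jz_j$ are thus feasible, whence
\begin{equation}\label{eq:stationary}
  0=\ip{\nabla F(x^*)}{z_j}=\ip g{z_j}+\sum_lw_l\ip{\omega_l}u\ip{\omega_l}{z_j}.
\end{equation}
All terms of the last sum are nonnegative.
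Suppose that $Qz_j\ne0$, and let $\lambda>0$ be the largest $w_l$ with $\ip{\omega_l}{z_j}\ne0$.
Then $-\ip g{z_j}\ge\lambda t_j$ by~\eqref{eq:stationary} and (P3).
Since $z_j/K$ is feasible in~\eqref{eq:gamma}, we get $t_j\le K\rho$.

Hence every $j$ with $t_j>\max\{\sigma,K\rho\}$ satisfies $Qz_j=0$ and $\ip{\nabla F(x^*)}{z_j}=0$.
Subtracting these terms from $x^*$ does not change the value of $F$.
The result is an optimal solution within distance $R$ of $\hat x$.

For the second claim, let $u_0$ be the partial sum over $J_0=\{j:Az_j=0\}$.
By~\eqref{eq:exchange},
\[
  F(\hat x+u_0)+F(x^*-u_0)\le F(\hat x)+F(x^*).
\]
The choice of $\hat x$ gives $F(\hat x+u_0)\ge F(\hat x)$, so $x'=x^*-u_0$ is optimal.
By the sign conditions in Lemma~\ref{lem:decomp}, $\norm{Au}_1=\sum_jt_j\norm{Az_j}_1$.
Therefore
\[
  \norm{x'-\hat x}\le K\sum_{j\notin J_0}t_j\le K\norm{Au}_1\le K\bigl(s(x^*)+\sigma\bigr)\le2Ks(x^*).
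\]
Now let $z$ be feasible in~\eqref{eq:gamma}.
Then $x'+z\in P$, so $\ip{\nabla F(x')}z\ge0$.
This gives
\[
  -\ip gz\le\sum_{l:\,w_l\le\lambda}w_l\ip{\omega_l}{x'-\hat x}\ip{\omega_l}z
  \le\lambda k(nM)^2\cdot2Ks(x^*).
\]
Thus $\rho\le2kn^2M^2Ks(x^*)$.
Together with $\sigma\le s(x^*)$, this proves $R\le\Gamma s(x^*)$.
\end{proof}

\subsection{Dropping inequalities}

\begin{lem}\label{lem:drop}
If $X^*\ne\emptyset$, one can efficiently find either an optimal solution, or an inequality that is strict at some optimal solution.
\end{lem}
\begin{proof}
If $R=0$, then $\hat x$ is optimal by Lemma~\ref{lem:scale}.
This includes the case $m=0$.
Otherwise apply Theorem~\ref{thm:main} to the program
\[
  \text{minimize } F(\hat x+Ry)\quad\text{subject to}\quad Ay\le(b-A\hat x)/R,
\]
with radius $1$ and $\eps=1/(4\Gamma mnM)$.
Its objective has height at most $M$, and by Lemma~\ref{lem:scale} it has a minimizer in $[-1,1]^n$.
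The number of bit operations and oracle calls is $\poly(n,m,k,\log M)$.
Each call is answered efficiently by evaluating the gradient and the constraints.

We obtain $x=\hat x+Ry$ with $\norm{x-x^*}\le R\eps$ for some $x^*\in X^*$.
Put $\eta=R/(\Gamma m)>0$.
The slacks of any inequality at $x$ and at $x^*$ differ by at most $nMR\eps=\eta/4$.
By Lemma~\ref{lem:scale}, some inequality has slack at least $\eta$ at $x^*$.
So an inequality with largest slack at $x$ has slack at least $\eta/2$ at $x^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}]
Test feasibility by Tardos's algorithm.
A feasible convex quadratic program attains its minimum unless there is a $z$ with $Az\le0$, $Qz=0$ and $\ip cz<0$, in which case it is unbounded~\cite{Eav}.
The condition $Qz=0$ means that $\ip{\omega_l}z=0$ whenever $w_l>0$.
So this test is also covered by Tardos's theorem, and we may assume $X^*\ne\emptyset$.

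Apply Lemma~\ref{lem:drop}.
If it returns an inequality, delete that inequality and repeat.
An optimal solution at which the inequality is strict remains locally optimal, and hence globally optimal.
Thus the optimal value is unchanged and still attained.
After at most $m$ deletions we obtain an optimal solution $\hat x$ of a relaxation with the same optimal value as the original program.

Any optimal solution $x^*$ of the original program is optimal for this relaxation too.
So $F$ is constant on the segment from $\hat x$ to $x^*$, which forces $\ip{\omega_l}{x^*}=\ip{\omega_l}{\hat x}$ whenever $w_l>0$.
Use Tardos's algorithm to minimize $\ip cx$ over
\[
  \{x\in P:\ip{\omega_l}x=\ip{\omega_l}{\hat x}\text{ whenever }w_l>0\},
\]
where $P$ is the original polyhedron.
This set contains $x^*$ and the quadratic part of $F$ is constant on it, so the result is optimal.

Each round starts from a subset of the original data.
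Encoding lengths therefore do not accumulate between rounds, and the algorithm is efficient.
\end{proof}

\section{Geometric programs}\label{sec:gp}

\subsection{Polynomial time in the Turing model}
Consider Problem~\ref{prob:gp}.
After rescaling $x$ by a common denominator of the exponents, we may assume $\omega_i\in\Omega_M$ with $\log M$ polynomial in the input length.
The $\omega_i$ span $\R^n$, since otherwise $\Phi$ would be affine along some direction and could not have a unique minimizer.
Stationarity at $x^*$ shows that $\theta=\sum_ip_i\omega_i$ for some positive $p_i$.
We can compute a rational such $p$ in polynomial time by linear programming.
For $\ell\in\R^k$ put
\[
  \Phi_\ell(x)=\sum_ie^{\ell_i+\ip{\omega_i}x}-\ip\theta x
  =\sum_i\bigl(e^{\ell_i+\ip{\omega_i}x}-p_i\ip{\omega_i}x\bigr).
\]
This function has height at most $M$.
It is strictly convex and coercive, so it has a unique minimizer $x(\ell)$.
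With logarithms taken entrywise, $x(\log q)=x^*$ and $x(\log p)=0$.

\begin{lem}[Sensitivity]\label{lem:lipschitz}
For all $\ell,\ell'\in\R^k$ we have $\norm{x(\ell')-x(\ell)}\le nK\norm{\ell'-\ell}$.
\end{lem}
\begin{proof}
Decompose $u=x(\ell')-x(\ell)=\sum_jt_jz_j$.
Subtracting the two stationarity conditions gives, for every $j$,
\[
  \sum_i\Bigl(e^{\ell'_i+\ip{\omega_i}{x(\ell')}}-e^{\ell_i+\ip{\omega_i}{x(\ell)}}\Bigr)\ip{\omega_i}{z_j}=0 .
\]
Suppose that $t_j>\norm{\ell'-\ell}$.
If $\ip{\omega_i}{z_j}\ne0$, then by (P3) the number $\ell'_i-\ell_i+\ip{\omega_i}u$ has the same sign as $\ip{\omega_i}{z_j}$, so the $i$th term is positive.
There is at least one such $i$, and the other terms vanish.
This is a contradiction, so all $t_j\le\norm{\ell'-\ell}$.
\end{proof}

We do not try to decide signs of sums of exponentials.
Instead we round each term to a floating-point number, which amounts to a small change of $\ell$.

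\begin{proof}[Proof of Theorem~\ref{thm:gp}]
By Lemma~\ref{lem:lipschitz}, $\norm{x^*}\le nK\norm{\log q-\log p}$.
This gives a radius $R$ of polynomial encoding length.
Let $L=H^n$ be the bound from Lemma~\ref{lem:cap}, and put $\eta=\eps/(2nK(1+KL))$.
We implement the oracle of Proposition~\ref{prop:locate}.

Given $x\in\Q^n$, compute numbers $P_i=m_i2^{e_i}$, with integers $m_i>0$ and $e_i$ written in binary, such that
\[
  \ell_i:=\log P_i-\ip{\omega_i}x\quad\text{satisfies}\quad|\ell_i-\log q_i|\le\eta .
\]
This takes polynomial time: approximate $(\log q_i+\ip{\omega_i}x)/\log2$ by a rational number, and exponentiate only its fractional part.
The vector $g=\sum_iP_i\omega_i-\theta$ is exactly $\nabla\Phi_\ell(x)$.

After clearing denominators, a sign query for $g$ asks for the sign of a sum of at most $k+1$ terms $c_j2^{f_j}$ with integers $c_j$ and $f_j$.
It can be answered exactly in polynomial time, as in~\cite{CKS}.
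Sort the terms by decreasing exponent and let $S=1+\sum_j|c_j|$.
Discard the leading term if it is zero.
If it is the only term, or its exponent exceeds the next one by more than $\log_2S$, it determines the sign.
Otherwise merge it into the next term and repeat.
Each merge adds only $O(\log S)$ bits to the leading coefficient.

Lemma~\ref{lem:cap} therefore gives a capping $\nu$ of $g$ with $\norm\nu_1\le L$ in polynomial time.
Proposition~\ref{prop:sharp}, applied to $\Phi_\ell$ without constraints, shows that $\norm{x-x(\ell)}\le K\ip\nu{x-x(\ell)}$.
Lemma~\ref{lem:lipschitz} gives $\norm{x(\ell)-x^*}\le nK\eta$.
Hence
\[
  \norm{x-x^*}\le K\ip\nu{x-x^*}+(1+KL)\,nK\eta=K\ip\nu{x-x^*}+\eps/2 .
\]
This is~\eqref{eq:field}, and Proposition~\ref{prop:locate} completes the proof.
\end{proof}

\subsection{An interior-point algorithm}
Finally we give an explicit iteration bound for $\theta=0$, allowing real data.
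Suppose that the convex hull of the $\omega_i$ lies between the Euclidean balls of radii $r_0>0$ and $R_0$ about the origin, and let $\beta=\norm q_1/\min_iq_i$.
By~\cite[Cor.~2.3 and Thm.~1.6]{BLNW}, we have $\norm{x^*}_2\le(\log\beta)/r_0$, and an interior-point method minimizes $\log\Phi$ to additive error $\delta$ in
\begin{equation}\label{eq:blnw}
  O\Bigl(\sqrt k\,\log\Bigl(k\,\frac{R_0}{r_0}\,\frac1\delta\,\log(k\beta)\Bigr)\Bigr)
\end{equation}
Newton iterations.

Let $\psi>0$ be a lower bound on the distance from any $\omega_i$ to any linear hyperplane that is spanned by exponents and does not contain $\omega_i$.
This is an analogue of the facet gap of~\cite{BLNW}, closely related to the $\delta$-distance of~\cite{BR}.
We treat one order of magnitude at a time, in the spirit of layered least squares~\cite{VY}.

\begin{thm}\label{thm:ipm}
Given $\psi$ and $0<\eps<1/R_0$, a point $x$ with $\norm{x-x^*}_2\le\eps$ can be computed in
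\[
  O\Bigl(n\sqrt k\,\log\Bigl(k\,\frac{R_0}{r_0}\,\frac1{\eps\psi}\,\log(k\beta)\Bigr)\Bigr)
\]
Newton iterations.
\end{thm}
\begin{proof}
Let $\delta=(\eps\psi/n)^2/(8k)$ and $E_0=\R^n$.
For $j=0,\dots,n-1$, let $\Phi_j$ be the sum of those terms of $\Phi$ that are not constant on the affine space $E_j$.
Compute $y\in E_j$ minimizing $\log\Phi_j$ on $E_j$ to error $\delta$.
Let $i^*$ index the largest term of $\Phi_j(y)$, and put
\[
  E_{j+1}=\{x\in E_j:\ip{\omega_{i^*}}x=\ip{\omega_{i^*}}y\}.
\]
Return the unique point of $E_n$.
Let $x_j$ be the minimizer of $\Phi$ on $E_j$, so that $x_0=x^*$ and $x_n$ is the output.
We claim that $\norm{x_{j+1}-x_j}_2\le\eps/n$.

Let $\pi_i$ be the terms of $\Phi_j(x_j)$, normalized to sum to $1$, and put $d_i=\ip{\omega_i}{y-x_j}$.
Then $\sum_i\pi_id_i=0$ and $1\le\sum_i\pi_ie^{d_i}\le1+2\delta$.
For $h(d)=1-(1+d)e^{-d}$ this gives $\sum_i\pi_ie^{d_i}h(d_i)\le2\delta$.
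The identity $h(d)=\int_0^dse^{-s}\,ds$ shows that $h(d)\ge\min\{d^2,1\}/4$.
Since $\pi_{i^*}e^{d_{i^*}}\ge1/k$ and $8k\delta<1$, we get $|d_{i^*}|\le\eps\psi/n$.

Now decompose $x_{j+1}-x_j=\sum_lt_lz_l$ as in Lemma~\ref{lem:decomp}, with the exponents in place of $\Omega_M$ and with Euclidean unit vectors $z_l$.
Each $z_l$ is parallel to $E_j$, and each $|\ip{\omega_i}{z_l}|$ is zero or at least $\psi$.
The sign conditions give $\ip{\nabla\Phi(x_{j+1})-\nabla\Phi(x_j)}{z_l}>0$.
So $z_l$ is not parallel to $E_{j+1}$, as otherwise both directional derivatives would vanish.
Thus $|\ip{\omega_{i^*}}{z_l}|\ge\psi$ for all $l$, and
\[
  \psi\sum_lt_l\le|\ip{\omega_{i^*}}{x_{j+1}-x_j}|=|d_{i^*}|\le\eps\psi/n .
\]
This proves the claim.

To count iterations, take the point of $E_j$ of least Euclidean norm as its origin.
That norm is at most $\norm{x_j}_2\le(\log\beta)/r_0+\eps$.
So the parameter $\beta_j$ of the $j$th program satisfies $\log\beta_j\le3(R_0/r_0)\log\beta+2$.
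Its exponents are the nonzero projections of the $\omega_i$ to the direction space of $E_j$.
Their convex hull still lies between the balls of radii $r_0$ and $R_0$ in that space, because $0$ is not a vertex of the projected polytope.
Applying~\eqref{eq:blnw} $n$ times and using $n\le k$ gives the bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} T.~Brunsch and H.~R\"oglin, \emph{Finding short paths on polytopes by the shadow vertex algorithm}, ICALP 2013.

\bibitem{BDMWW} P.~B\"urgisser, M.~L.~Do\u{g}an, V.~Makam, M.~Walter, and A.~Wigderson, \emph{Complexity of robust orbit problems for torus actions and the $abc$-conjecture}, CCC 2024; arXiv:2405.15368.

\bibitem{BLNW} P.~B\"urgisser, Y.~Li, H.~Nieuwboer, and M.~Walter, \emph{Interior-point methods for unconstrained geometric programming and scaling problems}, arXiv:2008.12110 (2020).

\bibitem{Chu} S.~Chubanov, \emph{A polynomial-time descent method for separable convex optimization problems with linear constraints}, SIAM J. Optim. \textbf{26} (2016).

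\bibitem{CKS} F.~Cucker, P.~Koiran, and S.~Smale, \emph{A polynomial time algorithm for Diophantine equations in one variable}, J. Symbolic Comput. \textbf{27} (1999).

\bibitem{DVZ} D.~Dadush, L.~A.~V\'egh, and G.~Zambelli, \emph{On finding exact solutions of linear programs in the oracle model}, SODA 2022.

\bibitem{DSW} M.~L.~Do\u{g}an, K.~Sakabe, and M.~Walter, \emph{Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters},  arXiv:2609.06633 (2026).

\bibitem{Eav} B.~C.~Eaves, \emph{On quadratic programming}, Management Sci. \textbf{17} (1971).

\bibitem{EY} K.~Etessami and M.~Yannakakis, \emph{On the complexity of Nash equilibria and other fixed points}, SIAM J. Comput. \textbf{39} (2010).

\bibitem{FT} A.~Frank and \'E.~Tardos, \emph{An application of simultaneous Diophantine approximation in combinatorial optimization}, Combinatorica \textbf{7} (1987).

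\bibitem{GS} F.~Granot and J.~Skorin-Kapov, \emph{Towards a strongly polynomial algorithm for strictly convex quadratic programs: an extension of Tardos' algorithm}, Math. Programming \textbf{46} (1990).

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver, \emph{Geometric algorithms and combinatorial optimization}, Springer, 1988.

\bibitem{HS} D.~S.~Hochbaum and J.~G.~Shanthikumar, \emph{Convex separable optimization is not much harder than linear optimization}, J. ACM \textbf{37} (1990).

\bibitem{Jia} H.~Jiang, \emph{Minimizing convex functions with rational minimizers}, J. ACM \textbf{70} (2023).

\bibitem{KTK} M.~K.~Kozlov, S.~P.~Tarasov, and L.~G.~Khachiyan, \emph{Polynomial solvability of convex quadratic programming}, Dokl. Akad. Nauk SSSR \textbf{248} (1979).

\bibitem{LLL} A.~K.~Lenstra, H.~W.~Lenstra, and L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982).

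\bibitem{MSW} K.~Murota, H.~Saito, and R.~Weismantel, \emph{Optimality criterion for a class of nonlinear integer programs}, Oper. Res. Lett. \textbf{32} (2004).

\bibitem{NOR} A.~Nemirovski, S.~Onn, and U.~G.~Rothblum, \emph{Accuracy certificates for computational problems with convex structure}, Math. Oper. Res. \textbf{35} (2010).

\bibitem{NY} A.~Nemirovski and D.~Yudin, \emph{Problem complexity and method efficiency in optimization}, Wiley, 1983.

\bibitem{Sak} K.~Sakabe, \emph{Nesterov's accelerated gradient for unbounded convex functions finds the minimum-norm point in the dual space}, arXiv:2602.08618 (2026).

\bibitem{SV} D.~Straszak and N.~K.~Vishnoi, \emph{Maximum entropy distributions: bit complexity and stability}, COLT 2019.

\bibitem{Tar} \'E.~Tardos, \emph{A strongly polynomial algorithm to solve combinatorial linear programs}, Oper. Res. \textbf{34} (1986).

\bibitem{VY} S.~A.~Vavasis and Y.~Ye, \emph{A primal-dual interior point method whose running time depends only on the constraint matrix}, Math. Programming \textbf{74} (1996).

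\bibitem{Veg} L.~A.~V\'egh, \emph{A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives}, SIAM J. Comput. \textbf{45} (2016).

\end{thebibliography}
\end{document}
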